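\documentclass[reqno,12pt,oneside,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\tMU}{\widetilde{\mathit{MU}}{}}
\newcommand{\CH}{\mathit{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Cok}{\operatorname{Cok}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

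\begin{document}

\title{Cobordism characteristic classes of surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The projection of an oriented surface bundle $E\to B$ has a complex
  cobordism class in $\MU^{-2}(B)$.  We prove that every stable
  characteristic class of surface bundles with values in complex
  cobordism is an unstable operation applied to this one class, and we
  find all relations.  The proof computes the Morava $K$-theory of the
  stable mapping class group at every prime and every height.  As an
  application we determine the image of the integral cycle class map
  $\CH^i(\MM_g)\to H^{2i}(\MM_g;\Z)$ for $g$ large compared to $i$.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\pi:E\to B$ be a bundle of closed connected oriented surfaces of
genus $g$.  Its vertical tangent bundle $T_\pi$ is a complex line
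bundle, so the Pontryagin--Thom construction gives a map of spectra
\[
  \alpha:\Sigma^\infty B_+\longrightarrow X=\CP^\infty_{-1}.
\]
Here $X$ is the Thom spectrum of $-L$, where $L$ is the universal line
bundle.  Let $u:X\to\Sigma^{-2}\MU$ be the Thom class.  Then
$u\circ\alpha=\pi_!(1)\in\MU^{-2}(B)$ is the cobordism class of the map
$\pi$.  Write $M_k=\Omega^\infty\Sigma^k\MU$ for the space representing
$\MU^k$, and $W$ for the identity component of $M_{-2}$.  Subtracting
the class of the fibre, we get
\[
  \xi(E)=\pi_!(1)-(1-g)[\CP^1]\in[B,W].
\]
Thus every class $\phi$ in the ordinary or generalised cohomology of $W$
gives a characteristic class $\phi(\xi(E))$.

These classes are stable.  Let $\Gamma_g$ be the mapping class group,
$\Gamma_\infty$ the stable mapping class group, and $Z$ the identity
component of $\Omega^\infty X$.  The adjoint of $\alpha$, translated into
$Z$, gives maps $B\Gamma_g\to Z$ and $B\Gamma_\infty\to Z$.  By
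\cite{Harer} and \cite{MW} the second is a homology equivalence, and the
first is one in a range of degrees tending to infinity with $g$.  We
write $\xi$ both for $\Omega^\infty u:Z\to W$ and for the resulting map
$B\Gamma_\infty\to W$.

The class $\xi$ satisfies some evident relations.  To a monomial
$\omega=c_1^{a_1}c_2^{a_2}\cdots$ of weight $|\omega|=\sum ia_i$ belongs a
Landweber--Novikov operation $S_\omega$ of degree $2|\omega|$.  For a
proper complex oriented map $f$ with virtual tangent bundle $T_f$, it
satisfies $S_\omega f_!(1)=f_!(\omega(T_f))$.  For $\omega=c_1^{i+1}$ and
$f=\pi$ this is the Miller--Morita--Mumford class
$\kappa_i^{\MU}\in\MU^{2i}(B)$.  All other $\omega$ give zero, since
$T_\pi$ has rank one.  Put
\[
  W'=\prod_\omega M_{2|\omega|-2},\qquad S=(S_\omega):W\to W',
\]
where $\omega$ runs through the monomials that are not powers of $c_1$.
Then $S\circ\xi$ is nullhomotopic.  The main results say that $\xi$
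accounts for all characteristic classes and $S$ for all relations.

\begin{thm}\label{thm:K}
  For every prime $p$ and every $n\geq1$, the Morava $K$-theory
  $K(n)_*(B\Gamma_\infty)$ is concentrated in even degrees.  The map
  $\xi_*$ carries it isomorphically onto the Hopf algebra kernel of
  \[
    S_*:K(n)_*(W)\to K(n)_*(W').
  \]
\end{thm}

\begin{thm}\label{thm:MU}
  The ring $\MU^*(B\Gamma_\infty)$ is torsion free, concentrated in even
  degrees, and Hausdorff in the skeletal topology.  The map
  \[
    \xi^*:\MU^*(W)\to\MU^*(B\Gamma_\infty)
  \]
  is surjective.  Its kernel is the closure of the ideal generated by
  $S^*\tMU^*(W')$.
\end{thm}

Ravenel and Wilson \cite{RW1} computed the homology of the spaces
$M_{2k}$ in any complex oriented theory in terms of formal group laws.
So both theorems give purely algebraic descriptions.  Operations cannot
be omitted from Theorem~\ref{thm:MU}: the $\kappa_i^{\MU}$ do not
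generate, because the first Chern class $\kappa_1/12$ of the Hodge bundle
lifts to cobordism.

Let $\MM_g$ be the moduli stack of smooth complex curves of genus
$g\geq2$.  It has the homotopy type of $B\Gamma_g$.

\begin{thm}\label{thm:cycles}
  For every $i$ there is a $g_0$ such that, for $g\geq g_0$, the
  following conditions on a class
  $z\in H^{2i}(\MM_g;\Z)=H^{2i}(B\Gamma_\infty;\Z)$ are equivalent.
  \begin{enumerate}[(i)]
  \item $z$ lies in the image of the cycle class map
    $\CH^i(\MM_g)\to H^{2i}(\MM_g;\Z)$.
  \item $z$ lifts to $\MU^{2i}(B\Gamma_\infty)$.
  \item $z=\phi(\xi)$ for some $\phi\in H^{2i}(W;\Z)$.
  \end{enumerate}
\end{thm}

Rationally, Mumford's conjecture \cite{MW} says that all stable classes
are algebraic and that they are generated by the $\kappa_i$.
Theorem~\ref{thm:cycles} is the integral replacement for this statement.
There are stable classes of even degree which fail the three conditions
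(Remark~\ref{rem:nonalg}).  On the other hand, the secondary classes
$\lambda_i$ which Galatius \cite{G2} defined by Toda brackets are of the
form $\phi(\xi)$.  This gives the following.

\begin{cor}\label{cor:secondary}
  Let $E\to B$ be a smooth projective family of curves over a smooth
  quasi-projective complex variety.  For every $p$ and $i$, every
  representative of $\lambda_i(E)\in
  H^{2i(p-1)-2}(B;\Z)/\Z\kappa_{i(p-1)-1}$ is the class of an algebraic
  cycle.
\end{cor}

The proof gives no estimate for $g_0$.  It also leaves open whether the
relations of Theorem~\ref{thm:MU} generate all relations among the
classes $\phi(\xi)$ in ordinary cohomology.

The mod $p$ homology of $B\Gamma_\infty$ was computed in \cite{G1}, and
the torsion free quotient of its cohomology was studied in \cite{GMT}.
Randal-Williams \cite{RWil} has recently begun the study of the classes
$\kappa_i^{\MU}$.  The model for Theorems~\ref{thm:K} and~\ref{thm:MU} is
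the work of Kashiwabara \cite{K1,K2}, who proved such results for
$QY=\Omega^\infty\Sigma^\infty Y$ when $Y$ is a space with even Morava
$K$-theory.  The new difficulty is that $X$ has a cell of dimension $-2$.
We deal with it by means of the Kahn--Priddy theorem, using that this
cell is attached by the circle transfer.  The passage from Morava
$K$-theory to cobordism uses a theorem of Ravenel, Wilson and Yagita
\cite{RWY}.  The implication (iii)$\Rightarrow$(i) in
Theorem~\ref{thm:cycles} follows a method of Vishik \cite{V}.

\section{The bar spectral sequence}\label{sec:bar}

In Sections \ref{sec:bar}--\ref{sec:transfer} we fix $p$ and $n$, and we
write $K_*Y=K(n)_*(Y)/(v_n-1)$.  This is a $\Z/2$-graded vector space
over $\F_p$, and there is a K\"unneth isomorphism.  In particular $K_*Y$
is a coalgebra.  For $p=2$ the K\"unneth isomorphism commutes with the
switch map only up to a term $Q_{n-1}\otimes Q_{n-1}$, where $Q_{n-1}$ is
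a stable derivation of odd degree \cite{Wu}.  We use commutativity only
where $Q_{n-1}$ acts as zero.

\begin{defn}
  An infinite loop space $G$ is \emph{even} if $K_*G$ is concentrated in
  even degrees.  It is \emph{reduced} if it is even and $K_*G$ has no
  nonzero nilpotent elements.  It is \emph{exterior} if $K_*G$ is the
  exterior algebra $\Lambda(V)$ on a space $V$ of odd primitive elements,
  which for $p=2$ are annihilated by $Q_{n-1}$.
\end{defn}

In each case $K_*G$ is a commutative and cocommutative Hopf algebra.  The
even Hopf algebras of this kind form an abelian category, and each is
faithfully flat over its Hopf subalgebras \cite{Ta}.  If $f:A\to A'$ is a
map of two even Hopf algebras, or of two exterior ones, change of rings
therefore gives an isomorphism of Hopf algebras
\begin{equation}\label{eq:change}
  \Tor^A(A',\F_p)\cong\Cok f\otimes\Tor^{\Ker f}(\F_p,\F_p).
\end{equation}
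A reduced Hopf algebra $A$ is the union of its finitely generated Hopf
subalgebras, and these are smooth.  So $\Tor^A(\F_p,\F_p)$ is the
exterior algebra on $\Tor_1$.  On the other hand,
$\Tor^{\Lambda(V)}(\F_p,\F_p)$ is the divided power algebra $D(V)$ on a
copy of $V$ in homological degree one.  Parity will always refer to total
degree, so $D(V)$ is even.

By a \emph{fibration} $G_1\to G_2\to G_3$ we mean a fibre sequence of
infinite loop spaces in which $\pi_0G_2\to\pi_0G_3$ is surjective.  Then
$G_3$ is the bar construction $B(G_2,G_1,*)$, and there is a natural,
strongly convergent spectral sequence
\begin{equation}\label{eq:bar}
  E^2=\Tor^{K_*G_1}(K_*G_2,\F_p)\Longrightarrow K_*G_3 .
\end{equation}
The differential $d^r$ lowers filtration by $r$, and the part of
$K_*G_3$ in filtration zero is the image of $K_*G_2$.  The spectral
sequence is one of left $K_*G_2$-modules.  If each of $G_1$ and $G_2$ is
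even or exterior, it is one of Hopf algebras.  See \cite{RW2} for this
method.

\begin{lem}\label{lem:red}
  Let $G_1\to G_2\to G_3$ be a fibration with $G_1$ reduced and $G_2$
  even.
  \begin{enumerate}[(i)]
  \item The image of $K_*G_2$ in $K_*G_3$ is isomorphic to the cokernel
    of $K_*G_1\to K_*G_2$.
  \item If $Y\to G_3$ is any map of spaces and $K_*Y$ is even, then the
    image of $K_*Y$ is contained in the image of $K_*G_2$.
  \item $BG_1$ is exterior.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $J$ be the cokernel in (i).  The kernel of $K_*G_1\to K_*G_2$ is
  reduced, so \eqref{eq:change} gives $E^2=J\otimes\Lambda(V)$.  Here $J$
  is even and has filtration zero, while $V$ is odd, primitive and of
  filtration one.  The generators are infinite cycles, so the spectral
  sequence collapses.  This proves (i).

  Suppose $y\in K_*G_3$ has filtration exactly $s\geq1$.  Its leading
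  term is a nonzero element of $J\otimes\Lambda^sV$.  The coproduct
  $\Lambda^sV\to\Lambda^{s-1}V\otimes V$ is injective, so the coproduct
  of $y$ has a nonzero component in $K_*G_3\otimes K_{\mathrm{odd}}G_3$.
  This is impossible if $y$ comes from an even coalgebra, which proves
  (ii).

  For (iii), take $G_2=*$.  Then $K_*BG_1$ is generated by the
  suspensions of elements of $K_*G_1$.  These are odd and primitive, and
  for $p=2$ they are annihilated by $Q_{n-1}$.  The square of such an
  element is even, lies in the augmentation ideal, and has filtration at
  most one.  Hence it is zero.
\end{proof}

\begin{lem}\label{lem:ext}
  Let $G_1\to G_2\to G_3$ be a fibration with $G_1$ exterior and $G_2$
  even.  Then $G_3$ and $BG_1$ are even, and
  $K_*G_2\to K_*G_3\to K_*BG_1$ is a short exact sequence of Hopf
  algebras.
\end{lem}
\begin{proof}
  The map $K_*G_1=\Lambda(V)\to K_*G_2$ vanishes on $V$, by parity.  So
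  $E^2=K_*G_2\otimes D(V)$, which is even, and the spectral sequence
  collapses.  The same holds for $G_1\to*\to BG_1$, where $E^2=D(V)$.
  Thus $K_*G_2\to K_*G_3$ is injective, and the map from its cokernel to
  $K_*BG_1$ is an isomorphism on associated graded objects.
\end{proof}

The next result lets us pass from a map to its fibre.

\begin{prop}\label{prop:fibre}
  Let $G_1\to G_2\to G_3$ be a fibration of connected infinite loop
  spaces.  Assume that $\Omega G_2$ and $\Omega G_3$ are exterior and that
  $K_*G_2\to K_*G_3$ is surjective.  Then all three spaces are even, and
  $K_*G_1\to K_*G_2\to K_*G_3$ is a short exact sequence of Hopf
  algebras.
\end{prop}
\begin{proof}
  The spaces $G_2$ and $G_3$ are even by Lemma~\ref{lem:ext}.  Write
  $\cA=K_*G_1$ and $K_*\Omega G_3=\Lambda(V)$.

  Consider first the spectral sequence of
  $\Omega G_2\to\Omega G_3\to G_1$.  By \eqref{eq:change} it has
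  $E^2=\Lambda(V_0)\otimes D(U_0)$.  Here $V_0$ is a quotient of $V$, in
  filtration zero, and $U_0$ is even, in filtration one.  We claim that
  for $p^k<r\leq p^{k+1}$ there is a splitting of Hopf algebras
  \[
    E^r=\Lambda(V_k)\otimes T_k\otimes D(U_k),
  \]
  where $V_k$ is a quotient of $V_0$, $U_k\subseteq U_0$, and
  $N=T_k\otimes D(U_k)$ is a Hopf subalgebra of $D(U_0)$ with $T_k$
  generated in filtrations less than $p^k$.

  Assume this for some $r$.  The odd primitives of $E^r$ are then the
  elements of $V_k$.  Since $d^r$ vanishes below filtration $r$, its
  restriction to $N_r$ kills decomposables and has primitive values, so it
  takes values in $V_k$.  This restriction determines $d^r$.  Indeed,
  suppose two Hopf algebra differentials of this bidegree agree on $N_r$.
  On an element of $N$ of least filtration where they differ, their
  difference would be an odd primitive of positive filtration, and there
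  are none.

  If $r<p^{k+1}$, then $N_r$ consists of decomposables, and so $d^r=0$.
  If $r=p^{k+1}$, then $x\mapsto\gamma_r(x)$ identifies $U_k$ with the
  indecomposables of $N$ in filtration $r$, and $d^r$ gives a linear map
  $\delta:U_k\to V_k$.  Put $U_{k+1}=\Ker\delta$ and
  $V_{k+1}=\Cok\delta$, and choose a basis $\{x\}$ for a complement of
  $U_{k+1}$.  By the uniqueness just proved, $d^r$ vanishes on
  $\Lambda(V_k)\otimes T_k\otimes D(U_{k+1})$, and
  $d^r\gamma_j(x)=\delta(x)\gamma_{j-r}(x)$.  The homology of
  $\Lambda(\delta x)\otimes D(x)$ has basis $\gamma_j(x)$, $j<r$.
  Adjoining these classes to $T_k$ gives $T_{k+1}$, and the claim follows.

  It follows that $E^\infty$ is the tensor product of an even algebra
  with $\Lambda(V')$, for some quotient $V'=V/V''$.  Hence $\Lambda(V')$
  is the image of $\Lambda(V)$ in $\cA$, and $\cA$ is a free right
  $\Lambda(V')$-module on even generators.  In particular
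  $\cA_0=\cA\otimes_{\Lambda(V)}\F_p$ is even.

  Now consider the spectral sequence of $\Omega G_3\to G_1\to G_2$.  It
  has
  \[
    E^2=\Tor^{\Lambda(V)}(\cA,\F_p)=\cA_0\otimes D(V'')
  \]
  as a left $\cA$-module.  This is even, so the spectral sequence
  collapses.  It maps to the spectral sequence of
  $\Omega G_3\to*\to G_3$, which also collapses and has $E^2=D(V)$.  The
  map $K_*G_2\to K_*G_3$ factors through
  \[
    \theta:\F_p\otimes_{\cA}K_*G_2\longrightarrow K_*G_3 .
  \]
  The associated graded of the source of $\theta$ is a quotient of
  $\F_p\otimes_\cA\cA_0\otimes D(V'')=D(V'')$, and $D(V'')\to D(V)$ is
  injective.  So $\theta$ is injective on associated graded objects.  It
  is also surjective, by assumption.  Therefore it is an isomorphism of
  filtered vector spaces, and $V''=V$.  Thus $\cA=\cA_0$ is even and
  injects into $K_*G_2$, with cokernel $K_*G_3$.
\end{proof}

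\section{Spectra with even cells}\label{sec:even}

In this section and the next, all spectra are localised at $p$.  We use
two known results.

\begin{thm}\label{thm:known}
  \begin{enumerate}[(i)]
  \item \textup{(\cite{Wilson}, \cite{RW1})} For every $k\in\Z$, the
    integral homology of the identity component of $M_{2k}$ is a
    polynomial algebra of finite type on generators of even degree.
  \item \textup{(\cite{K1}, \cite{St})} The algebra
    $\bigoplus_{j\geq0}K_*B\Sigma_j$ is a polynomial algebra on even
    generators.
  \end{enumerate}
\end{thm}

By (i) and the Atiyah--Hirzebruch spectral sequence, $M_{2k}$ is reduced
for every $k\in\Z$.  By (ii), $QS^{2k}$ is reduced for every $k\geq0$.
Indeed, $K_*QS^0$ is a localisation of the algebra in (ii), by group
completion.  For $k>0$, the May--Milgram filtration of $QS^{2k}$ is
multiplicative, and its quotients are the Thom spaces of $k$ times the
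complex permutation representations of the $\Sigma_j$.  These have even
$K$-homology, so the associated graded algebra of $K_*QS^{2k}$ is the
algebra in (ii).

We say that a spectrum \emph{has even cells} if it has a cell structure
with finitely many cells in each dimension, all of them in even dimensions
$\geq0$.  Equivalently, it is connective and its homology is free, of
finite type and concentrated in even degrees.

\begin{prop}\label{prop:even}
  \begin{enumerate}[(i)]
  \item If $A$ has even cells, then $\Omega^\infty A$ is reduced and
    $\Omega^\infty\Sigma A$ is exterior.
  \item Let $A'\to A\to A''$ be a cofibre sequence of spectra with even
    cells, where $A''$ has no $0$-cells.  Then
    \[
      K_*\Omega^\infty A'\to K_*\Omega^\infty A\to K_*\Omega^\infty A''
    \]
    is a short exact sequence of Hopf algebras.
  \item If $A$ has even cells, then
    $K_*\Omega^\infty A\to K_*\Omega^\infty(\MU\wedge A)$ is injective.
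  \end{enumerate}
\end{prop}
\begin{proof}
  By Lemma~\ref{lem:red}(iii), the second half of (i) follows from the
  first.  So (i) holds for finite wedges of spheres.  Let $A_k$ be the
  $2k$-skeleton of $A$, and assume that $\Omega^\infty A_{k-1}$ is
  reduced.  Lemma~\ref{lem:ext}, applied to the fibration
  \[
    \Omega^\infty\Sigma^{-1}(A_k/A_{k-1})\to\Omega^\infty A_{k-1}
    \to\Omega^\infty A_k,
  \]
  shows that $K_*\Omega^\infty A_k$ is an extension of two reduced Hopf
  algebras.  The Frobenius endomorphism is injective on both of them,
  hence also on the extension.  Passing to the colimit over $k$ proves
  (i).

  In (ii), the spectrum $\Sigma^{-2}A''$ has even cells.  So
  $\Omega^\infty\Sigma^{-1}A''$ is exterior, and Lemma~\ref{lem:ext}
  applies.  Finally, (iii) is the case
  $A\to\MU\wedge A\to(\MU/S^0)\wedge A$ of (ii).
\end{proof}

\section{The circle transfer}\label{sec:transfer}

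This section contains the proof of Theorem~\ref{thm:K}.  We suppress
$\Sigma^\infty$ from the notation for suspension spectra.  The bottom cell
of $X$ gives a cofibre sequence
\begin{equation}\label{eq:X}
  S^{-2}\to X\to\CP^\infty_+\xrightarrow{\ \partial\ }S^{-1}
  \xrightarrow{\ j\ }\Sigma X,
\end{equation}
where $\partial$ is the circle transfer.  Let $C$ be the cofibre of
$u:X\to\Sigma^{-2}\MU$, and let $C_0$ be the cofibre of the unit
$S^{-2}\to\Sigma^{-2}\MU$.  There is a cofibre sequence
$\CP^\infty_+\to C_0\to C$.  The composite $C_0\to C\to\Sigma X$ equals
the composite of the boundary map $C_0\to S^{-1}$ with $j$.

Under the Thom isomorphisms, $u_*$ is the map
$H_*\CP^\infty\to H_*BU$ induced by $-L$.  This map is split injective,
and it is bijective in degrees $0$ and $2$.  So both $C_0$ and $C$ have
even cells, and $C$ has no $0$-cells.

The transfer of the covering $EC_p\to BC_p$ is a map
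$\tau:BC_{p+}\to S^0$.  Let $\epsilon:BC_{p+}\to S^0$ be the collapse map
and $q:BC_{p+}\to BC_p$ the quotient by the base point.  Then
$\tau-p\epsilon=\lambda\circ q$ for a stable map $\lambda:BC_p\to S^0$.

\begin{thm}[Kahn--Priddy \cite{KP}]\label{thm:KP}
  After localisation at $p$, the map
  $\Omega^\infty\lambda:QBC_p\to Q_0S^0$ has a right homotopy inverse as a
  map of spaces.
\end{thm}

\begin{lem}\label{lem:transfer}
  There is a map $t:\CP^\infty_+\to\Sigma^{-1}BC_p$ whose fibre $X'$ has
  even cells, and such that
  $j\circ\lambda\circ t:\CP^\infty_+\to\Sigma X$ is nullhomotopic.
\end{lem}
\begin{proof}
  The circle bundle of $L^p$ is $BC_p\to\CP^\infty$.  Its transfer $t_p$
  is part of a cofibre sequence
  \[
    \Sigma^{-2}BC_{p+}\to(\CP^\infty)^{-L^p}\to\CP^\infty_+
    \xrightarrow{\ t_p\ }\Sigma^{-1}BC_{p+}
  \]
  analogous to \eqref{eq:X}.  Put $t=q\circ t_p$.  Then $X'$ is the
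  quotient of the Thom spectrum $(\CP^\infty)^{-L^p}$ by its bottom cell
  $S^{-2}$, so it has even cells.

  Transitivity of transfers for $ES^1\to ES^1/C_p\to\CP^\infty$ gives
  $\tau\circ t_p=\partial$.  Naturality gives
  $\epsilon\circ t_p=\partial\circ\psi$, where $\psi$ is the self-map of
  $\CP^\infty$ which classifies $L^p$.  Therefore
  $\lambda\circ t=\partial\circ(1-p\psi)$, and $j\circ\partial=0$.
\end{proof}

\begin{prop}\label{prop:onto}
  The map $K_*M_{-2}\to K_*\Omega^\infty C$ is surjective.
\end{prop}
\begin{proof}
  Since $\pi_{-1}\Sigma^{-2}\MU=0$, the sequence
  $M_{-2}\to\Omega^\infty C\to\Omega^\infty\Sigma X$ is a fibration in the
  sense of Section~\ref{sec:bar}.  By Lemma~\ref{lem:red}(i), it suffices
  to prove that $\Omega^\infty C\to\Omega^\infty\Sigma X$ is zero on
  reduced $K$-homology.  By Proposition~\ref{prop:even}(ii), the map
  $K_*\Omega^\infty C_0\to K_*\Omega^\infty C$ is surjective.  So it
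  suffices to prove the same for the composite
  \begin{equation}\label{eq:comp}
    \Omega^\infty C_0\to\Omega Q_0S^0\xrightarrow{\ j\ }
    \Omega^\infty\Sigma X.
  \end{equation}

  By Theorem~\ref{thm:KP}, the first map in \eqref{eq:comp} lifts through
  $\lambda$ to a map of spaces $\ell:\Omega^\infty C_0\to\Omega QBC_p$.
  Consider the fibration
  \[
    \Omega^\infty X'\to Q(\CP^\infty_+)\xrightarrow{\ t\ }\Omega QBC_p .
  \]
  Its first two terms are reduced by Proposition~\ref{prop:even}(i), and
  so is $\Omega^\infty C_0$.  By Lemma~\ref{lem:red}(ii), the image of
  $\ell_*$ is contained in the image of $t_*$.  Hence the image of
  \eqref{eq:comp} in $K$-homology is contained in that of
  $j\circ\lambda\circ t$.  This map is null by Lemma~\ref{lem:transfer}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
  The space $\Omega^\infty C$ is simply connected, so there is a fibration
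  of connected spaces
  \[
    Z\xrightarrow{\ \xi\ }W\to\Omega^\infty C.
  \]
  The space $\Omega W=M_{-3}=BM_{-4}$ is exterior by
  Lemma~\ref{lem:red}(iii).  The space $\Omega^\infty\Sigma^{-1}C$ is
  exterior by Proposition~\ref{prop:even}(i), since $\Sigma^{-2}C$ has
  even cells.  All components of $M_{-2}$ have the same image in
  $K_*\Omega^\infty C$, so $K_*W\to K_*\Omega^\infty C$ is surjective by
  Proposition~\ref{prop:onto}.  Proposition~\ref{prop:fibre} now shows that
  $K_*Z$ is even and is the kernel of $K_*W\to K_*\Omega^\infty C$.  By
  Proposition~\ref{prop:even}(iii), it is also the kernel of
  $K_*W\to K_*\Omega^\infty(\MU\wedge C)$.

  It remains to identify this last map with $S_*$.  The operations
  $S_\omega$, for all monomials $\omega$, form a topological basis of
  $\MU^*(\Sigma^{-2}\MU)$.  Those with $\omega$ a power of $c_1$ pull back
  to a topological basis of $\MU^*(X)$, and the others pull back to zero.
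  The latter therefore form a topological basis of $\MU^*(C)$.  They
  define an equivalence
  $\MU\wedge C\simeq\prod_\omega\Sigma^{2|\omega|-2}\MU$, under which
  $W\to\Omega^\infty(\MU\wedge C)$ becomes $S:W\to W'$.
\end{proof}

\section{Complex cobordism}\label{sec:MU}

Spectra are no longer localised.  For a CW complex $Y$ of finite type,
$Y^{(d)}$ denotes the $d$-skeleton.  We use the following theorem of
Ravenel, Wilson and Yagita \cite{RWY}: if $K(n)^*(Y)$ is concentrated in
even degrees for all $n\geq1$, then so is $P(1)^*(Y)$, where $P(1)=BP/p$.

\begin{lem}\label{lem:RWY}
  Let $Y$ be a space of finite type with $K(n)_*Y$ even for all $p$ and
  $n$.
  \begin{enumerate}[(i)]
  \item $\MU^{\mathrm{ev}}(Y)$ is torsion free, and
    $\MU^{\mathrm{odd}}(Y)$ is divisible.
  \item Suppose also that the image of $\MU^*(Y)$ spans $H^*(Y;\Q)$.  Then
    the towers $\{\MU^k(Y^{(d)})\}_d$ satisfy the Mittag-Leffler condition,
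    $\MU^k(Y)$ is their limit, and $\MU^{\mathrm{odd}}(Y)=0$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The spectrum $\MU/p$ is a product of even suspensions of $P(1)$.  So
  $(\MU/p)^{\mathrm{odd}}(Y)=0$ for every $p$, which is equivalent to (i).

  In (ii), the Chern--Dold character shows that $\MU^k(Y)$ and
  $\MU^k(Y^{(d+1)})$ have images of the same rank in the finitely
  generated group $\MU^k(Y^{(d)})$.  The images of the $\MU^k(Y^{(e)})$,
  $e>d$, form a decreasing chain between these two, so they stabilise.
  Hence $\MU^k(Y)$ is an inverse limit of finitely generated groups.  Such
  a limit has no nonzero divisible subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MU}]
  The spaces $Z$, $W$ and $W'$ are simply connected and of finite type.
  The sequence $0\to\pi_*Z\to\pi_*W\to\pi_*W'$ is rationally exact.  So
  $\xi^*:H^*(W;\Q)\to H^*(Z;\Q)$ is surjective, and its kernel is the
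  ideal generated by $S^*\tilde H^*(W';\Q)$.  By
  Theorem~\ref{thm:known}(i), all integral cohomology classes of $W$ and
  of $W\times W'$ lift to $\MU$.  Hence Theorem~\ref{thm:K} and
  Lemma~\ref{lem:RWY} give the first sentence of the theorem.

  Let $Y_1$ be the mapping cone of $\xi:Z\to W$.  A nullhomotopy of
  $S\circ\xi$ extends the map $(\id,S):W\to W_+\wedge W'$ to a map
  \[
    \delta:Y_1\to W_+\wedge W'.
  \]
  Let $Y_2$ be the mapping cone of $\delta$.  By Theorem~\ref{thm:K},
  $\tilde K_*Y_1$ is the quotient vector space $K_*W/K_*Z$.  The map
  $\delta_*$ is induced by
  $x\mapsto(1\otimes S_*)\Delta x-x\otimes1$.  The kernel of this map is
  by definition the Hopf algebra kernel of $S_*$, which is $K_*Z$.  So
  $\delta_*$ is injective, and both $K_*Y_1$ and $K_*Y_2$ are even, for
  all $p$ and $n$.

  By the first paragraph, $\delta^*$ is surjective in rational cohomology.
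  So Lemma~\ref{lem:RWY}(ii) applies to $Y_1$ and gives
  $\MU^{\mathrm{odd}}(Y_1)=0$.  This proves that $\xi^*$ is surjective on
  $\MU^*$.

  Let $J$ be the kernel of $\xi^*$, that is, the image of $\tMU^*(Y_1)$ in
  $\MU^*(W)$.  Let $J_0\subseteq J$ be the image of
  $\tMU^*(W_+\wedge W')$.  Since $W_+\wedge W'$ has no cobordism in odd
  degrees, the cokernel of $\delta^*:\tMU^k(W_+\wedge W')\to\tMU^k(Y_1)$ is
  $\tMU^{k+1}(Y_2)$ for $k$ even.  This group is divisible by
  Lemma~\ref{lem:RWY}(i).  So $J/J_0$ is divisible, and $J$ and $J_0$ have
  the same image in each of the finitely generated groups
  $\MU^k(W^{(d)})$.  Moreover $J$ is closed, since $\MU^*(Z)$ is
  Hausdorff.  Thus $J$ is the closure of $J_0$.  By the K\"unneth theorem,
  the ideal generated by $S^*\tMU^*(W')$ is dense in $J_0$.
\end{proof}

\section{Algebraic cycles}\label{sec:cycles}

In this section a variety is a smooth quasi-projective variety over $\C$.
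A class in $H^*(B;\Z)$ is \emph{algebraic} if it lies in the image of
$\CH^*(B)$.  Let $\Omega^*$ denote algebraic cobordism.  We use the
following results of Levine and Morel \cite{LM}.  There is a realisation
map $\Omega^k(B)\to\MU^{2k}(B)$ which commutes with pullback and with
projective pushforward.  For a connected $B$, every class in
$\Omega^*(B)$ becomes constant on a dense open subset.  A class which
vanishes on the complement of a closed subset $D$ is a sum of pushforwards
along projective maps from connected varieties, each with image in $D$.

The next statement is closely related to Vishik's classification of
unstable operations \cite{V}, and the induction in its proof is modelled
on his.

\begin{prop}\label{prop:alg}
  Let $B$ be a variety, and let $x\in\MU^{2k}(B)$ be in the image of
  $\Omega^k(B)$.  Then $\phi(x)$ is algebraic for every
  $\phi\in H^*(M_{2k};\Z)$.
\end{prop}
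\begin{proof}
  Call a class $x\in\MU^{2k}(B)$ \emph{good} if $\phi(x)$ is algebraic for
  all $\phi$.  We may assume that $B$ is connected.  Constant classes are
  good.  Goodness also has the following three properties.

  (a) A sum of good classes is good.  Each component of $M_{2k}$ has
  torsion free homology of finite type, so $\phi(x+y)$ is a finite sum of
  products $\phi'(x)\phi''(y)$.

  (b) Let $i:D\to B$ be a smooth divisor with normal bundle $N$, and let
  $y\in\MU^{2k-2}(D)$ be good.  Then $i_!y$ is good.  Indeed, $i_!y$ is
  represented by a composite
  \[
    B\to D^N\to(\CP^\infty)^L\wedge(M_{2k-2})_+\to M_{2k},
  \]
  where the first map is the collapse onto the Thom space and the second
  classifies $N$ and $y$.  Pulling back a class $\phi$ of positive degree
  to the third space gives classes $\phi_m\in H^*(M_{2k-2};\Z)$ such that
  \[
    \phi(i_!y)=i_!\Big(\sum_m c_1(N)^m\phi_m(y)\Big).
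  \]

  (c) Let $\rho:\tilde B\to B$ be a projective birational map of
  varieties.  If $\rho^*x$ is good, then $x$ is good, since
  $\phi(x)=\rho_!\rho^*\phi(x)=\rho_!\phi(\rho^*x)$.

  Now argue by induction on $\dim B$.  Given $x\in\Omega^k(B)$, choose a
  constant $c$ such that $x-c$ vanishes on a dense open subset $U$.  By
  resolution of singularities, there is a projective birational map of
  varieties $\rho:\tilde B\to B$ such that the complement of $\rho^{-1}U$
  is a union of smooth divisors $i_\nu:D_\nu\to\tilde B$.  A map from a
  connected variety into this union factors through some $D_\nu$.  Hence
  \[
    \rho^*x=c+\sum_\nu(i_\nu)_!\,y_\nu,\qquad y_\nu\in\Omega^{k-1}(D_\nu).
  \]
  The realisations of the $y_\nu$ are good by induction.  So the
  realisation of $x$ is good by (a), (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
  Conditions (ii) and (iii) are equivalent by Theorem~\ref{thm:MU}, since
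  $\MU^*(W)\to H^*(W;\Z)$ is surjective.

  We compare them with (i).  Lemma~\ref{lem:RWY}(ii) applies to $Z$, so
  there is a $d>2i$ such that $\MU^{2i}(Z^{(d)})$ and $\MU^{2i}(Z)$ have
  the same image in $\MU^{2i}(Z^{(2i+1)})$.  Restriction
  $H^{2i}(Z;\Z)\to H^{2i}(Z^{(2i+1)};\Z)$ is injective.  So a class in
  $H^{2i}(Z;\Z)$ lifts to $\MU^{2i}(Z)$ as soon as its restriction lifts
  to $\MU^{2i}(Z^{(d)})$.  Choose $g_0\geq2$ so that $B\Gamma_g\to Z$ is a
  homology isomorphism in degrees $\leq d$ for $g\geq g_0$.

  The Chow groups of $\MM_g$ and the cycle class map are computed on
  approximations by varieties \cite{EG,To2}.  That is, there is a variety
  $B$ with a map $B\to\MM_g$ which induces isomorphisms on $\CH^i$ and on
  homology in degrees $\leq d$.  Let $\pi:E\to B$ be the corresponding
  family of curves.  The class $\xi(E)$ is the realisation of
  \[
    [E\to B]-(1-g)[\mathbb{P}^1]\in\Omega^{-1}(B).
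  \]
  So (iii) implies (i), by Proposition~\ref{prop:alg}.

  Conversely, an algebraic class on $B$ lifts to $\MU^{2i}(B)$, because
  every subvariety has a resolution of singularities \cite{To1}.  The
  cofibre of $\Sigma^\infty B_+\to\Sigma^\infty Z_+$ is $d$-connected, so
  the inclusion of $Z^{(d)}$ factors stably through $B$.  Hence if $z$
  satisfies (i), its restriction to $Z^{(d)}$ lifts to cobordism.  By the
  choice of $d$, it satisfies (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:secondary}]
  Let $v:\Sigma^{-2}\MU\to\Sigma^{-2}H\Z$ be the Thom class.  Let
  $\beta\mathcal{P}^i$ denote the integral Bockstein of the $i$th reduced
  power, or of $\mathrm{Sq}^{2i}$ if $p=2$.  Up to sign, $\lambda_i(E)$ is
  the Toda bracket $\{\beta\mathcal{P}^i,v\circ u,\alpha\}$, and its
  indeterminacy is $\Z\kappa_{i(p-1)-1}$ \cite{G2}.

  Let $e:\Sigma^\infty(M_{-2})_+\to\Sigma^{-2}\MU$ be the evaluation map.
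  We have $v\circ e=0$ since a space has no cohomology in degree $-2$, and
  $\beta\mathcal{P}^i\circ v=0$ since $\MU$ has no cohomology in odd
  degrees.  Choose
  \[
    \phi\in\{\beta\mathcal{P}^i,v,e\}\subseteq H^{2i(p-1)-2}(M_{-2};\Z).
  \]
  The standard inclusions for Toda brackets give
  \[
    \phi(\pi_!1)\in\{\beta\mathcal{P}^i,v,u\circ\alpha\}
    \subseteq\{\beta\mathcal{P}^i,v\circ u,\alpha\}.
  \]
  This class is algebraic by Proposition~\ref{prop:alg}, and so is
  $\kappa_{i(p-1)-1}$.
\end{proof}

\begin{rem}\label{rem:nonalg}
  The argument of Atiyah and Hirzebruch \cite{AH} gives stable classes of
  even degree which are not algebraic.  Let $p$ be odd.  Then
  $B\Sigma_\infty^+$ is a $p$-local retract of $Z$ \cite{Ti}.  Write
  $H^*((C_p)^3;\F_p)=\Lambda(y_1,y_2,y_3)\otimes\F_p[x_1,x_2,x_3]$ with
  $\beta y_m=x_m$.  Transfer from $\Sigma_p\times\Sigma_{N-p}$ to
  $\Sigma_N$ gives classes $e_a\in H^*(B\Sigma_\infty;\F_p)$ which
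  restrict to $\sum_m y_mx_m^{a(p-1)-1}$ on
  $(C_p)^3\subseteq\Sigma_{3p}$.  On this subgroup, $e_1,e_2,e_3$ are
  linearly independent over $\F_p[x_1,x_2,x_3]$.  The coefficient of $e_3$
  in $Q_1\beta(e_1e_2e_3)$ is $\pm(s_1s_3-s_2^2)\neq0$, where
  $s_a=\sum_m x_m^{a(p-1)}$ and $Q_1$ is the Milnor operation.  So the
  integral Bockstein of $e_1e_2e_3$ gives a torsion class in
  $H^{12p-14}(B\Gamma_\infty;\Z)$ which does not lift to cobordism.
\end{rem}

\end{document}
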